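\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\bs}{\mathbin{\natural}}
\newcommand{\Y}{\mathcal{Y}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[Subgroups of exponential index]{Nonabelian spin structures and subgroups of exponential index in the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any $C$ and all sufficiently large $g$, we classify the subgroups of index at most $C^{2g}$ in the mapping class group of a closed surface of genus $g$. Up to bounded index, they are the stabilizers of the epimorphisms from the fundamental group of the unit tangent bundle onto groups of order at most $C$. Such epimorphisms are a nonabelian version of higher spin structures. We show that Dehn twists generate a subgroup of bounded index in their stabilizers, and we find the asymptotic degree of the smallest alternating quotient of the mapping class group.
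\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact oriented surface of genus $g$ whose boundary is empty or connected, and let $\Pi(S)=\pi_1(UTS)$ be the fundamental group of its unit tangent bundle. The oriented fibre defines a central element $\zeta\in\Pi(S)$. A $\Z/r\Z$-spin structure is a homomorphism $\Pi(S)\to\Z/r\Z$ which sends $\zeta$ to one.

The stabilizers of these structures in the mapping class group $\Mod(S)$ occur as monodromy groups of linear systems and of strata of abelian differentials. This led Salter \cite{Sa19}, Hamenst\"adt \cite{H21} and Calderon and Salter \cite{CS21} to study their generation by Dehn twists. These stabilizers are also unusually large. Their index is roughly $r^{2g}$, while for $g\geq 3$ a proper normal subgroup has index at least $|\mathrm{Sp}(2g,\Z/2\Z)|>2^{g^2}$ \cite{KP20}. The purpose of this article is to show that exponential index characterizes spin mapping class groups, once arbitrary finite groups are allowed as coefficients.

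\begin{defi}
Let $G$ be a finite group. A \emph{$G$-spin structure} on $S$, or a \emph{spin structure of order $|G|$}, is an epimorphism $\phi:\Pi(S)\to G$.
\end{defi}

We always write $z=\phi(\zeta)$. This is a central element of $G$, and if it is trivial then $\phi$ is just a regular cover of $S$.

If $S$ has boundary, we put the basepoint over the boundary, which mapping classes fix pointwise, and we let $\Mod(S)[\phi]$ be the stabilizer of $\phi$. If $S$ is closed, $\Mod(S)[\phi]$ is the stabilizer of the conjugacy class of $\phi$. In both cases $\Mod(S)[\phi]'$ denotes the commutator subgroup, and $\Mod(S)\langle\phi\rangle$ denotes the stabilizer of $\ker\phi$. Our main result is

\begin{theo}\label{main}
For every $C\geq 2$ there are numbers $g_0$ and $L$ such that the following holds for $g\geq g_0$.
\begin{enumerate}
\item For every subgroup $\Gamma\subset\Mod(S)$ of index at most $C^{2g}$ there is a spin structure $\phi$ of order at most $C$ with
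\[\Mod(S)[\phi]'\subset\Gamma\subset\Mod(S)\langle\phi\rangle.\]
The kernel of $\phi$ is uniquely determined by $\Gamma$.
\item If $\phi$ is any $G$-spin structure with $|G|\leq C$, then $\Mod(S)[\phi]'$ has index at most $L$ in $\Mod(S)\langle\phi\rangle$. The index in $\Mod(S)$ of any group between these two lies between $L^{-1}|G|^{2g}$ and $L|G|^{2g}$.
\end{enumerate}
\end{theo}

No assumption is made on $\Gamma$ other than the bound on its index. The group $G$ has to be reconstructed from the set $\Mod(S)/\Gamma$. We state two consequences for the closed surface $\Sigma_g$.

\begin{coro}\label{count}
For fixed $C$, the number of conjugacy classes of subgroups of index at most $C^{2g}$ in $\Mod(\Sigma_g)$ is bounded independently of $g$. The finite limits as $g\to\infty$ of numbers of the form $[\Mod(\Sigma_g):\Gamma]^{1/2g}$ are precisely the positive integers.
\end{coro}

For example, if $C<3$ and $g$ is large, then a proper subgroup of index at most $C^{2g}$ has bounded index in the stabilizer of a $\Z/2\Z$-spin structure in the classical sense, or in the stabilizer of a nonzero class in $H^1(\Sigma_g,\Z/2\Z)$.

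\begin{coro}\label{simple}
Let $g$ be large in terms of $C$. A finite simple quotient of $\Mod(\Sigma_g)$ which has a proper subgroup of index at most $C^{2g}$ is either $\mathrm{PSp}(2g,\Z/p\Z)$ for a prime $p\leq C$, or an alternating group. The smallest $n\geq 5$ such that $\Mod(\Sigma_g)$ surjects onto $A_n$ is $(\frac14+o(1))\,60^{2g-2}$.
\end{coro}

One half of the proof is a generation theorem. An oriented simple closed curve $c$ lifts to $UTS$ by its unit tangents, so $\phi(c)\in G$ is defined up to conjugacy. Call $c$ \emph{admissible} if $\phi(c)$ is trivial and some simple closed curve $a$ with $\phi(a)=z$ crosses $c$ exactly once. Let $T_c$ be the Dehn twist about $c$.

\begin{theo}\label{twists}
Let $\phi$ be a spin structure of order at most $K$, and let $g$ be large in terms of $K$. Then $\Mod(S)[\phi]'$ is generated by the elements $T_cT_d^{-1}$ with $c,d$ admissible. Its index in $\Mod(S)[\phi]$ is bounded in terms of $K$.
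\end{theo}

The closest earlier result to Theorem \ref{main} is due to Berrick, Gebhardt and Paris \cite{BGP14}. They proved for $g\geq 3$ that, up to conjugacy, there are exactly two proper subgroups of index at most $2^{g-1}(2^g+1)$, namely the two classical spin mapping class groups. Their theorem covers small genus, while our $g_0$ comes from a compactness argument and is not explicit. Ivanov's congruence subgroup problem \cite{Iv06} asks if every subgroup of finite index contains the kernel of the outer action on some finite quotient of $\pi_1(S)$. A positive answer would not by itself identify the subgroups of a given index.

For trivial $z$, the groups $\Mod(S)[\phi]$ were studied by Dunfield and Thurston \cite{DT06}, who constructed the alternating quotients in Corollary \ref{simple}, and by Putman \cite{Pu23}, who proved homological stability for them.

The proof is organized as follows. In Section \ref{graphs} we show that a graph of one-holed tori with prescribed spin values is connected. In Section \ref{push} we combine this with a disk pushing subgroup to find generators. These two sections follow the plan of \cite{H21}, and they use a theorem of \cite{CS23} in genus five. Section \ref{structure} contains the proof of Theorem \ref{twists} and the index estimates. Finiteness of the abelianization is deduced there from a theorem of Galatius and Randal-Williams \cite{GRW17}.

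Section \ref{local} contains the main new argument. For a random point of a finite $\Mod(S)$-set we consider its orbits under the mapping class groups of subsurfaces. These random variables have total entropy $O(g)$. This forces some of them to behave like the values of a random homomorphism on a subsurface, and the multiplication in the target can be read off from embedded triangles. The argument is in the spirit of de Finetti's theorem, of its version for braid groups \cite{GK09}, and of Weil's construction of a group from a generic composition law \cite{We55}. In Section \ref{global} we pass from a subsurface to all of $S$, using the random subproducts of \cite{BCFLS95}, and complete the proofs.

\section{Graphs of handles with fixed spin values}\label{graphs}

Until closed surfaces are treated in Section \ref{global}, the boundary of $S$ is connected and not empty. A homomorphism from $\Pi(S)$ to a finite group is viewed as a spin structure onto its image. In Sections \ref{graphs}--\ref{structure} we fix an integer $K$ and a $G$-spin structure $\phi$ with $|G|\leq K$, and we put
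\[m=m(K)=4K^2+5.\]

\subsection{Spin structures and framings}

Fix an interval $I\subset\partial S$. The inward normal vectors along $I$ form a contractible set, which we use as the basepoint of $\Pi(S)\cong\pi_1(S)\times\langle\zeta\rangle$. We normalize $\zeta$ to be the lift of the oriented boundary of a disk.

The twist $T_c$ changes a loop in $UTS$ by inserting conjugates of the lift of $c$ and of its inverse. Hence $T_c$ preserves $\phi$ if $\phi(c)=1$. We also need

\begin{lemma}\label{annulus}
Let $\Delta$ be a disk in the interior of an annulus $A$. A homomorphism defined on $\pi_1(UT(A-\Delta))$ which kills the lifts of both components of $\partial A$ factors through $\pi_1(UTA)$.
\end{lemma}
\begin{proof}
The two lifts and $\zeta$ generate $\pi_1(UT(A-\Delta))$. On these generators the homomorphism agrees with the pull-back of the homomorphism on $\pi_1(UTA)=\Z^2$ which kills the lift of the core and has the given value on $\zeta$.
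\end{proof}

A \emph{summand} of $S$ is a subsurface with connected boundary which meets $\partial S$ in a subinterval of $I$. Summands are considered up to isotopy through summands. If $X,Y$ are disjoint summands and $X$ lies to the left of $Y$ along $I$, we write $X\bs Y$ for their boundary connected sum. The group $\Pi(X\bs Y)$ is the amalgamated product of $\Pi(X)$ and $\Pi(Y)$ over $\langle\zeta\rangle$. For every summand $X$ we can write $S=X\bs Y=Y'\bs X$. Here $Y$ and $Y'$ are isotopic as subsurfaces, so $\Mod(Y)=\Mod(Y')$ in $\Mod(S)$.

Simple loops based at $I$ are oriented from their left to their right endpoint. With this convention, a product from left to right of simple loops in disjoint summands is simple.

A \emph{framing} of a summand $U$ is a homomorphism $w:\Pi(U)\to\Z$ with $w(\zeta)=1$. It \emph{induces} $\phi$ on $U$ if $\phi|U=z^w$. Such a framing exists exactly when $\phi(\Pi(U))=\langle z\rangle$. The Arf invariant of $w$ is $\sum_i(w(a_i)+1)(w(b_i)+1)\in\Z/2\Z$, where $a_i,b_i$ is a geometric symplectic basis. The first part of the following theorem is proved in \cite{RW14,Ka18}, and the second in \cite{CS23} (see Theorem B there).

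\begin{theorem}\label{framed}
\begin{enumerate}
\item If $U$ has genus at least $2$, two framings are in the same $\Mod(U)$-orbit if and only if their Arf invariants agree.
\item If $U$ has genus at least $5$, the stabilizer $\Mod(U)[w]$ is generated by the Dehn twists about the nonseparating curves $c$ with $w(c)=0$.
\end{enumerate}
\end{theorem}

\subsection{The graph of standard handles}

Fix a model one-holed torus with oriented curves $a,b$ which cross once. A \emph{handle} is a summand of genus one together with an orientation preserving parametrization by the model, up to isotopy. If $H$ is a handle and $S=H\bs V$, then the stabilizer of $H$ is $\Mod(V)$.

A handle is \emph{standard} if $\phi(a)=z$ and $\phi(b)=1$. Standard handles are a based version of the vertices of the graph $\mathcal{CG}_1^{++}$ in the appendix of \cite{H21}. The admissible curves are precisely the curves $b$ of standard handles. The next lemma adapts a pigeonhole argument from \cite{DT06}.

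\begin{lemma}\label{exists}
Every summand of genus at least $2K^2$ contains a standard handle.
\end{lemma}
\begin{proof}
Let $\bar\phi:\pi_1(S)\to G/\langle z\rangle$ be the induced homomorphism. In a sum of $K$ handles with based loops $a_i,b_i$, two of the $K+1$ elements $\bar\phi(a_1\cdots a_i)$, $0\leq i\leq K$, coincide. So this sum contains a nonseparating simple loop in $\ker\bar\phi$, and hence a handle with $\bar\phi(a)=1$.

A summand of genus $K^2$ therefore contains $K$ disjoint handles with $\bar\phi(a_i)=1$. By the same argument some product $b_i\cdots b_k$ lies in $\ker\bar\phi$. It is freely homotopic to a simple closed curve which crosses the curve $a_i$ once. A neighborhood of these two curves, joined to $I$ by a band, is a summand of genus one on which $\bar\phi$ is trivial.

Thus in genus $2K^2$ we find a summand of genus two on which $\phi$ is induced by a framing. By the first part of Theorem \ref{framed}, it contains a handle on which this framing has the values $(1,0)$.
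\end{proof}

Let $\mathcal H$ be the graph whose vertices are the standard handles, and whose edges join disjoint handles.

\begin{lemma}\label{connected}
For $g\geq m$ the graph $\mathcal H$ is connected.
\end{lemma}
\begin{proof}
Put $k=2K^2$. Since $g\geq 2k+1$, any two summands of genus $k$ are joined by a sequence of such summands in which consecutive terms are disjoint (Theorem D of \cite{Pu23}). Given two standard handles, choose such a sequence whose first term is disjoint from the first handle and whose last term is disjoint from the second. By Lemma \ref{exists} we can pick a standard handle in each term.
\end{proof}

A \emph{standard block} $(U,w)$ is a sum $U$ of five standard handles, with the framing $w$ which has the values $(1,0)$ on each of them. This framing induces $\phi$.

Every nonseparating curve $c\subset U$ with $w(c)=0$ is admissible. To see this, choose a curve $d\subset U$ which crosses $c$ once. By Theorem \ref{framed}, the surface $U-(c\cup d)$ contains nonseparating curves with any prescribed value of $w$. A band sum of $d$ with a suitable one of these has $w=1$ and still crosses $c$ once.

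Let $E(S)$ be the group generated by the Dehn twists about admissible curves. Let $D(S)$, also written $D_\phi$, be the group generated by the elements $T_cT_d^{-1}$ with $c,d$ admissible. Both are normal subgroups of $\Mod(S)[\phi]$. By Theorem \ref{framed}, $E(S)$ contains $\Mod(U)[w]$ for every standard block.

\begin{lemma}\label{transitive}
Let $g\geq m$. Then $E(S)$ is transitive on the vertices of $\mathcal H$, and $D(S)$ is the commutator subgroup of $E(S)$. If $S=H\bs V$ with $H$ standard, then
\[\Mod(S)[\phi]=D(S)\cdot\Mod(V)[\phi].\]
\end{lemma}
\begin{proof}
In a standard block $(U,w)$, the complement of any handle on which $w$ has the values $(1,0)$ has genus four and Arf invariant zero. By Theorem \ref{framed}, all such handles lie in one $\Mod(U)[w]$-orbit. Two adjacent vertices of $\mathcal H$ extend to a standard block by Lemma \ref{exists}. Transitivity now follows from Lemma \ref{connected}.

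In particular the generators of $E(S)$ are conjugate in $E(S)$, so $D(S)$ is contained in the commutator subgroup. Equality holds because $E(S)/D(S)$ is cyclic. Transitivity also gives $\Mod(S)[\phi]=E(S)\cdot\Mod(V)[\phi]$. As $V$ contains an admissible curve, we may replace $E(S)$ by $D(S)$.
\end{proof}

\section{The disk pushing subgroup and generation by Dehn twists}\label{push}

Let $H$ be a handle and write $S=H\bs V$. Join $I$ to the right hand side of the curve $a$ by an arc in $H$ whose interior misses $a\cup b$. Let $V^+$ be a regular neighborhood of the union of $V$, $I$, $a$ and this arc. Cap off the boundary circle of $V^+$ on the left of $a$ by a disk $\Delta$. The surface $V^+\cup\Delta$ retracts onto $V$, so pushing $\Delta$ defines a homomorphism
\[P:\Pi(V)\to\Mod(V^+)\to\Mod(S)\]
(Section 4.2.5 of \cite{FM12}). If $\phi(a)=z$, then the restriction of $\phi$ to $V^+$ is pulled back from $V^+\cup\Delta$. We use three properties of $P$. They do not require $G$ to be finite.

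\begin{enumerate}
\item[(P1)] $fP(\gamma)f^{-1}=P(f_*\gamma)$ for all $f\in\Mod(V)$.
\item[(P2)] Suppose that $\phi(a)=z$. Then $\phi\circ P(\gamma)$ agrees with $\phi$ on $V^+$, and its value on a suitably based lift of $b$ is $\phi(\gamma)^{\pm1}\phi(b)$. In particular, $P(\gamma)$ preserves $\phi$ if $\phi(\gamma)=1$.
\item[(P3)] If $\gamma$ is conjugate to the lift of a simple closed curve $c\subset V$, then $P(\gamma)=T_{c_1}T_{c_2}^{-1}$. Here $c_1,c_2\subset V^+$ bound an annulus in $V^+\cup\Delta$ which contains $\Delta$ and whose core is isotopic to $c$.
\end{enumerate}

Property (P1) is naturality. Property (P3) is seen by rotating the annulus through a full turn. For (P2), note that $P(\gamma)$ is isotopic to the identity in $V^+\cup\Delta$, by an isotopy which drags $\Delta$ along $\gamma$. The curve $b$ meets $V^+$ in a single arc from the outer boundary to $\partial\Delta$, and the isotopy prolongs this arc by $\gamma^{\pm1}$.

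Suppose that $\phi(a)=z$ and that the curve $c$ in (P3) is admissible in $V$. Then $c_1$ and $c_2$ are admissible in $S$. Indeed, each of them is crossed once by a curve in $V^+\cup\Delta$ with value $z$, and this curve can be moved off $\Delta$.

\begin{lemma}\label{kernel}
If $\phi(a)=z$ and the genus of $V$ is at least $m$, then $P(\ker\phi|V)\subset D(S)$.
\end{lemma}
\begin{proof}
By the preceding remark it suffices to show that $\ker\phi|V$ is normally generated by the lifts of the admissible curves of $V$. Let $\psi:\Pi(V)\to\tilde G$ be the quotient by their normal closure. Then $\phi|V$ factors through $\psi$.

Write $V=H_1\bs V_1$, where $H_1$ is a standard handle with curves $a_1,b_1$ and pushing map $P_1$. Apply (P3) to an admissible curve in $V_1$. The two resulting curves are admissible, so Lemma \ref{annulus} yields $\psi(a_1)=\psi(\zeta)$. Thus (P2) applies to $\psi$. As $\psi(b_1)=1$, we also have $\psi(\Pi(V_1))=\tilde G$.

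Now let $\gamma\in\ker\phi|V_1$. Then $P_1(\gamma)$ preserves $\phi$, so the curve $P_1(\gamma)(b_1)$ is admissible and is killed by $\psi$. Property (P2) for $\psi$ shows that $\psi(\gamma)=1$. Hence $\tilde G\to G$ is injective.
\end{proof}

For a standard block $(U,w)$ let $D_U$ be the group generated by the elements $T_cT_d^{-1}$, where $c,d\subset U$ are nonseparating and $w(c)=w(d)=0$. This group depends only on $(U,w)$.

\begin{proposition}\label{generate}
Let $g>m$ and $S=H\bs V$, and let $U=H\bs U_0$ be a standard block with first handle $H$ and with $U_0\subset V$. Then $D(S)$ is generated by $D_U$ and $P(\ker\phi|V)$.
\end{proposition}
\begin{proof}
Let $\Lambda\subset E(S)$ be the group generated by $\Mod(U)[w]$ and $P(\ker\phi|V)$. We first show that $\Lambda=E(S)$.

Let $c$ be admissible in $V$. Join $c$ to $\partial\Delta$ by an arc in $V^+$ which misses $b$, and let $c'$ be the band sum of $c$ and $\partial\Delta$ along this arc. By (P3) we have $T_cT_{c'}^{-1}\in\Lambda$. The curve $b$ misses $c$ and crosses $c'$ once. So the element $T_b^{-1}T_cT_{c'}^{-1}$ of $\Lambda$ maps $b$ to $c'$. It follows that $T_{c'}\in\Lambda$, and then $T_c\in\Lambda$. Thus $E(V)\subset\Lambda$.

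The neighbors of $H$ in $\mathcal H$ which lie to its right are the standard handles of $V$. By Lemma \ref{transitive} they form a single $E(V)$-orbit, and the second handle of $U$ is one of them. That handle lies in the $\Mod(U)[w]$-orbit of $H$. For the neighbors on the left we argue in the same way with $S=V'\bs H$ and $U=U_0'\bs H$, using $E(V')=E(V)$. So the orbit $\Lambda H$ contains all neighbors of $H$. By Lemma \ref{connected} it contains all vertices of $\mathcal H$. Hence every admissible curve lies in $\Lambda b$, and $\Lambda=E(S)$.

Let $\Lambda_0$ be the group generated by $D_U$ and $P(\ker\phi|V)$. Lemma \ref{kernel} shows that $\Lambda_0\subset D(S)$. Choose a nonseparating curve $c\subset U_0$ with $w(c)=0$. The twist $T_c$ normalizes $D_U$, and by (P1) it normalizes $P(\ker\phi|V)$. Together with $\Lambda_0$ it generates $\Lambda$. Thus $\Lambda_0$ is normal in $E(S)$ with cyclic quotient, and therefore it contains $D(S)$.
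\end{proof}

\section{Structure of the spin mapping class group}\label{structure}

In this section we prove Theorem \ref{twists} and the second part of Theorem \ref{main} for surfaces with boundary. Call a summand \emph{bounding} if it is a sum of handles with $\phi(a)=z$.

\begin{lemma}\label{bounding}
Let $S=B\bs V$ or $S=V\bs B$, where $B$ is bounding, $V$ has genus at least $m$, and $\phi(\Pi(V))=G$. Then the orbit of $\phi$ contains a spin structure which agrees with $\phi$ on $V$ and for which all handles of $B$ are standard. Moreover,
\[\Mod(S)[\phi]=D(S)\cdot\Mod(V)[\phi].\]
\end{lemma}
\begin{proof}
By symmetry and induction on the number of handles we may assume that $S=H\bs V$ for a single handle $H$. By (P2) there is some $h=P(\gamma)$ such that $H$ is standard for $\psi=\phi\circ h$, and $\psi|V=\phi|V$. For $f\in\Mod(V)[\phi]$, property (P1) and Lemma \ref{kernel} give
\[h^{-1}fhf^{-1}=P(\gamma^{-1}f_*\gamma)\in D_\psi.\]
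Together with Lemma \ref{transitive} this shows that
\[\Mod(S)[\psi]=D_\psi\cdot\Mod(V)[\phi]=D_\psi\cdot h^{-1}\Mod(V)[\phi]h.\]
Now conjugate by $h$.
\end{proof}

\begin{lemma}\label{double}
Let $X,X'$ have the same genus. Every spin structure on $X$ extends to a spin structure on $X\bs X'$ which is bounding and has the same image on $X'$ as on $X$. The same holds for $X'\bs X$.
\end{lemma}
\begin{proof}
View $X\bs X'$ as the double of $X$ along a boundary interval. Choose disjoint arcs $x_i\subset X$ with endpoints in this interval which cut $X$ into a disk. Their mirror images $x_i'$ form a free basis of $\pi_1(X')$. The curves $c_i=x_i\cup x_i'$ are disjoint, their complement is connected, and their number equals the genus of $X\bs X'$. So they are the curves $a$ of a decomposition into handles. Since $c_i$ is freely homotopic to $x_i(x_i')^{-1}$, we can achieve $\phi(c_i)=z$ by assigning to a lift of $x_i'$ the value of a lift of $x_i$ times a suitable power of $z$.
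\end{proof}

\begin{proposition}\label{abelian}
If $g\geq 3m$ then $\Mod(S)[\phi]'=D(S)$, and
\[|G|^{2g-4m}\leq[\Mod(S):\Mod(S)[\phi]]\leq|G|^{2g}.\]
\end{proposition}
\begin{proof}
By Lemma \ref{exists}, $S$ is the sum of $g-m$ standard handles and a summand $V_3$ of genus $m$. Then $\phi(\Pi(V_3))=G$. Use Lemma \ref{double} to extend $\phi|V_3$ to $V_2\bs V_3$. Use it again to extend the structure on $V_2$ to a bounding structure on $V_1\bs V_2$. Put $Y=V_1\bs V_2\bs V_3$ and add $g-3m$ standard handles on the left. By Lemma \ref{bounding} the resulting spin structure on $S$ lies in the orbit of $\phi$, so we may assume that it equals $\phi$.

Both $V_1\bs V_2$ and $V_2\bs V_3$ are bounding, and $\phi$ is onto on each $V_i$. By Lemma \ref{bounding}, each of the two commuting groups $\Mod(V_1)[\phi]$ and $\Mod(V_3)[\phi]$ surjects onto $\Mod(Y)[\phi]/D(Y)$. So this quotient is abelian. By the same lemma it surjects onto $\Mod(S)[\phi]/D(S)$. Hence $\Mod(S)[\phi]'\subset D(S)$. The reverse inclusion follows from Lemma \ref{transitive}.

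There are $|G|^{2g}$ homomorphisms $\Pi(S)\to G$ with $\zeta\mapsto z$, which gives the upper bound. For the lower bound write $S=X\bs X'\bs V_3$, where $X'$ has genus $m$. Consider any of the $|G|^{2g-4m}$ homomorphisms $\Pi(X)\to G$ with $\zeta\mapsto z$. For this homomorphism, $X$ is a sum of standard handles and a summand of genus $m$. By Lemma \ref{double} it has a bounding extension to $X\bs X'$. Extend further by $\phi|V_3$. The result lies in the orbit of $\phi$ by Lemma \ref{bounding}.
\end{proof}

We use Theorem 1.5 of \cite{GRW17} in dimension two, where it says the following. Let $\theta:B\to BO(2)$ be a map with $B$ connected. Consider the moduli space of surfaces with a $\theta$-structure which is prescribed on the nonempty boundary and whose underlying map to $B$ is $1$-connected. Stabilize infinitely often by adding one-holed tori, each containing two curves which cross once and near which the $\theta$-structure extends over a disk. Then the limit has the homology of $\Omega^\infty MT\theta$, where $MT\theta$ is the Thom spectrum of the negative of the plane bundle classified by $\theta$.

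\begin{proposition}\label{finite}
If $g$ is large in terms of $K$, then the order of $H_1(\Mod(S)[\phi],\Z)$ is bounded in terms of $K$.
\end{proposition}
\begin{proof}
The pair $(S,\phi)$ is obtained from one of finitely many pairs of genus $m$ by adding standard handles. Fix one of these pairs, and let $A_k$ be the abelianization of the stabilizer after $k$ standard handles have been added. The groups $A_k$ are finitely generated. By Lemma \ref{transitive} and Proposition \ref{abelian}, the maps $A_k\to A_{k+1}$ are onto for large $k$. Hence they are eventually isomorphisms, and it suffices to show that $(\varinjlim A_k)\otimes\Q=0$.

Put $\hat G=(G\times\mathbb R)/\langle(z^{-1},1)\rangle$. This is an extension of $\mathbb R/\Z=SO(2)$ by $G$. Let $\theta:B\hat G\to BO(2)$ be the induced map. A $\theta$-structure compatible with the orientation is a principal $G$-bundle over $UTS$ with monodromy $z$ along the fibre. So $\phi$ defines a $\theta$-structure, and its underlying map is $1$-connected because $\phi$ is onto.

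The fibre of $B\hat G\to BSO(2)$ is $BG$. Therefore the space of $\theta$-structures which are prescribed on $\partial S$ has contractible components, and the component of $(S,\phi)$ in the moduli space is a classifying space for $\Mod(S)[\phi]$. In a standard handle, the curves $a$ and $T_b(a)$ cross once and both have the value $z$. Thus the quoted theorem applies and gives $\varinjlim A_k=\pi_1(MT\theta)$. By the Thom isomorphism and finiteness of $G$,
\[\pi_1(MT\theta)\otimes\Q=H_3(B\hat G,\Q)=H_3(BSO(2),\Q)=0.\qedhere\]
\end{proof}

The index of $\Mod(S)[\phi]$ in $\Mod(S)\langle\phi\rangle$ is at most $|\mathrm{Aut}(G)|$. So Propositions \ref{abelian} and \ref{finite} prove Theorem \ref{twists} and the second part of Theorem \ref{main} if $S$ has boundary.

\section{Spin structures from actions on finite sets}\label{local}

In this section no spin structure is given. Our goal is

\begin{proposition}\label{localprop}
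Let $C\geq2$ and $j\geq3$, and let $g$ be large in terms of $C$ and $j$. Let $\Mod(S)$ act on a set $\Omega$ with $|\Omega|\leq C^{2g}$, and let $F\subset S$ be a subsurface of genus $j$ with connected boundary. Then at least half of the points $x\in\Omega$ are fixed by $\Mod(F)[\phi_x]'$ for some spin structure $\phi_x$ on $F$ of order at most $C^{160}$.
\end{proposition}

It is essential that the bound on the order does not depend on $j$.

\subsection{A group law from triangles}

Fix a point $p\in\partial F$. The ends of disjoint arcs at $p$ are ordered from left to right. In this section a \emph{loop} is an isotopy class of nonseparating simple loops in $F$ based at $p$, oriented from the left end to the right end. A \emph{system} is a set of loops which are disjoint away from $p$ and have connected complement. It is \emph{full} if it has $2j$ elements, and then it is a free basis of $\pi_1(F)$. The $\Mod(F)$-orbit of a system is determined by the order of the ends of its loops.

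A \emph{triangle} is a triangular region in $F$ which is embedded except that all its corners lie at $p$, and in which any two sides form a system. Number the corners from left to right and let $\lambda_{ik}$ be the side from corner $i$ to corner $k$. Then $\lambda_{13}=\lambda_{12}\lambda_{23}$ in $\pi_1(F)$. The triangle is \emph{positive} if its oriented boundary passes through the corners in the cyclic order $(1,2,3)$, and \emph{negative} otherwise. The triangles of each sign form one $\Mod(F)$-orbit.

If a full system contains two sides of a triangle, replacing one of them by the third side is called a \emph{slide}. Any two full systems are connected by a sequence of slides \cite{ABP09,Be10}.

Represent a loop $\lambda$ by a curve which is orthogonal to $\partial F$ at both ends. Its unit tangents, followed by a counterclockwise half turn, define an element $\hat\lambda\in\Pi(F)$. The side $\lambda_{13}$ of a triangle is obtained by joining $\lambda_{12}$ to $\lambda_{23}$ with a half turn at the second corner, and the sense of this half turn depends on the sign of the triangle. Hence, after multiplying all $\hat\lambda$ by a fixed power of $\zeta$, we have for a fixed $\epsilon=\pm1$
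\begin{equation}\label{lifts}
\hat\lambda_{13}=\hat\lambda_{12}\hat\lambda_{23}\ \text{ (positive triangles)},\qquad
\hat\lambda_{13}=\hat\lambda_{12}\hat\lambda_{23}\zeta^\epsilon\ \text{ (negative triangles)}.
\end{equation}

\begin{lemma}\label{group}
Let $(\rho_\lambda)$ be a family of random variables with values in a countable set, indexed by the loops, whose joint law is $\Mod(F)$-invariant. Assume that the variables of any system are independent, and that for every triangle each of the three variables is almost surely a function of the other two.

Then the $\rho_\lambda$ are uniformly distributed on a finite set $Q$. There are a group structure on $Q$ and a central element $z\in Q$ such that almost surely there is a homomorphism $\phi:\Pi(F)\to Q$ with $\phi(\zeta)=z$ and $\phi(\hat\lambda)=\rho_\lambda$ for all $\lambda$.
\end{lemma}
\begin{proof}
Let $\mu$ be the common law of the $\rho_\lambda$ and let $Q$ be its support. For a triangle write $\rho_{ik}$ for the variable of $\lambda_{ik}$. By invariance there are two binary operations on $Q$ such that $\rho_{13}=\rho_{12}\cdot\rho_{23}$ for all positive triangles and $\rho_{13}=\rho_{12}\circ\rho_{23}$ for all negative triangles. For each operation, any two of the three values can be prescribed and determine the third. Computing the probability that $\rho_{12}=x$ and $\rho_{23}=y$ in three ways gives
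\[\mu(x)\mu(y)=\mu(x)\mu(x\cdot y)=\mu(y)\mu(x\cdot y).\]
So $\mu$ is uniform and $Q$ is finite.

Now consider a quadrilateral with all corners at $p$, numbered from left to right, in which any three sides form a system. Every cyclic order of the corners occurs. Indeed, we can attach the corners of an abstract quadrilateral to a collar of $\partial F$ in any order, and since $j\geq3$ the result embeds in $F$ with connected complement.

The sides and diagonals form four triangles. The values on three sides are arbitrary and determine all six values. The values $x=\rho_{12}$, $y=\rho_{23}$, $u=\rho_{34}$ also determine all six. By counting, every triple $(x,y,u)\in Q^3$ occurs. Compute $\rho_{14}$ once from the triangles $123$ and $134$, and once from $234$ and $124$. Four of the cyclic orders give the following identities.
\[
\begin{array}{ll}
(1,2,3,4):\quad (x\cdot y)\cdot u=x\cdot(y\cdot u),\qquad &
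(1,2,4,3):\quad (x\cdot y)\circ u=x\cdot(y\circ u),\\[2pt]
(2,1,3,4):\quad (x\circ y)\cdot u=x\circ(y\cdot u),&
(1,3,2,4):\quad (x\circ y)\cdot u=x\cdot(y\circ u).
\end{array}
\]
By the first identity, $(Q,\cdot)$ is a group. The second and third give $x\circ y=xz_0y$ with $z_0=1\circ1$. The fourth shows that $z_0$ is central.

Put $z=z_0^\epsilon$. Define $\phi$ by $\phi(\zeta)=z$ and by $\phi(\hat\lambda)=\rho_\lambda$ for the loops of one full system. By (\ref{lifts}), if the latter equation holds for two sides of a triangle then it holds for the third. So it is preserved by slides, and hence it holds for all loops.
\end{proof}

\subsection{Entropy of orbits}

To prove Proposition \ref{localprop}, fix $C$ and $j$ and consider any sequence of actions as in the proposition with $g\to\infty$. The symbol $o(1)$ refers to this sequence.

Let $x\in\Omega$ be uniformly distributed, and let $\Ent$ denote Shannon entropy. For a subsurface $R\subset S$ let $[R]$ be the orbit of $x$ under the group of mapping classes supported in the interior of $R$. This is a random variable. If $R_1\subset R_2$ up to isotopy, then $[R_1]$ determines $[R_2]$. Joint entropies of such variables do not change if all subsurfaces are moved by the same mapping class.

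Put $n=\lfloor g/2\rfloor$. Embed in $S$ the double cover of a round disk in $\mathbb C$ branched at $0,1,\dots,n+1$. The preimages $c_i$ of the segments $[i-1,i]$ form a chain of curves. Let $N(s,t)$ be a regular neighborhood of $c_s\cup\dots\cup c_t$. The mapping class $T_{c_1}\cdots T_{c_{n+1}}$ sends $c_i$ to $c_{i+1}$ for $i\leq n$, so entropies are invariant under a common shift of the indices. For $2\leq s\leq t\leq n$ define
\[e(s,t)=\Ent\bigl([N(2,t)]\,\big|\,[N(1,s)]\bigr).\]
This number does not increase when the interval $[s,t]$ is enlarged. By shift invariance,
\[e(u,u)=\Ent([N(1,u-1)])-\Ent([N(1,u)]).\]
The sum of these terms is at most $\log|\Omega|$. So for large $g$, the average of $e(u,u)$ over $u\in[2,n]$ is at most $\kappa=5\log C$.

\begin{lemma}\label{plateau}
There are intervals $J\subset[2,n]$ with $|J|\to\infty$ and numbers $d\leq3\kappa$ with the following property. For each fixed $\eta>0$ we have $e(s,t)=d+o(1)$, uniformly for all $[s,t]\subset J$ with $t-s\geq\eta|J|$.
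\end{lemma}
\begin{proof}
Let $k$ be an integer which tends to infinity so slowly that $k^{k^3}=o(n)$. Divide $[2,n]$ into $k$ nearly equal intervals, divide each of these in the same way, and continue for $k^3$ steps. Let $e_\ell(u)$ be the value of $e$ on the interval of step $\ell$ which contains $u$. Then
\[0\leq e_0(u)\leq e_1(u)\leq\dots\leq e(u,u).\]
Hence for some $\ell<k^3$ the average of $e_{\ell+1}-e_\ell$ is at most $\kappa/k^3$. By Markov's inequality there is an interval $J$ of step $\ell$ on which $e$ has a value $d\leq3\kappa$, and over which the average of $e_{\ell+1}-e_\ell$ is at most $3\kappa/k^3$. On each of the $k$ pieces of $J$, the value of $e$ is then at most $d+6\kappa/k^2$. For large $g$, every subinterval of $J$ of length at least $\eta|J|$ contains one of these pieces. The lemma follows by monotonicity.
\end{proof}

Choose even integers $s<t$ close to the two points which divide $J$ into thirds. All choices of $F$ in Proposition \ref{localprop} are equivalent under $\Mod(S)$, so we may take
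\[F=N(1,2j)\ \subset\ R=N(1,s)\ \subset\ R^+=N(1,t).\]
We realize these surfaces as preimages of nested round disks. Each of them has connected boundary.

The preimage of the ray $(-\infty,0]$ in $R^+$ is an arc $\tau$, and $R^+-\tau$ is isotopic to $N(2,t)$. Outside $F$, the arc $\tau$ consists of two arcs $\tau_1,\tau_2$ which end at points $p,q\in\partial F$. Let $\alpha$ be the union of $\tau_1$, $\tau_2$ and the arc $\alpha_F\subset\partial F$ which leaves $p$ to the right and ends at $q$.

\begin{lemma}\label{arc}
Let $\beta$ be an embedded arc which consists of $\tau_1$, $\tau_2$ and an arc in $F$. Let $R^-\subset R$ be a subsurface with connected boundary, of genus at least $s/2-j-1$, which meets $\beta$ in a single nonseparating arc. Then
\[\Ent([R^+-\beta]\mid[R^-])=d+o(1).\]
\end{lemma}
\begin{proof}
The surface $R^+-(R\cup\tau)$ is a double cover of a disk with at least one branch point, so it is connected. Every component of $R-(R^-\cup\beta)$ meets $\partial R$. Hence $R^+-(R^-\cup\beta)$ is connected. Let $s^-$ be twice the genus of $R^-$. By the classification of surfaces, some mapping class takes $(R^-,R^+,\beta)$ to $(N(1,s^-),R^+,\tau)$. So the entropy equals $e(s^-,t)$, and Lemma \ref{plateau} applies.
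\end{proof}

For a system $\Y$ in $F$ put
\[Z_\Y=[R^+-(\alpha\cup\Y)],\qquad W=([R],Z_\emptyset),\]
and write $Z_\lambda=Z_{\{\lambda\}}$. The variable $W$ is invariant under $\Mod(F)$. The variable $Z_\Y$ determines $Z_\lambda$ for every loop $\lambda$ in a regular neighborhood of $\Y$. For all full systems $\Y$, the variable $Z_\Y$ equals $Z_F=[N(2j+2,t)]$.

\begin{lemma}\label{additive}
For every system $\Y$, both $\Ent(Z_\Y\mid W)$ and $\Ent((Z_\lambda)_{\lambda\in\Y}\mid W)$ are equal to $|\Y|d+o(1)$.
\end{lemma}
\begin{proof}
We begin with an upper bound. Choose nearly equally spaced integers $s=u_0<u_1<\dots<u_{2j+1}=t$. The chain rule, shift invariance and Lemma \ref{plateau} give
\begin{align*}
\Ent(Z_F\mid[R])&\leq\sum_{i=1}^{2j+1}\Ent\bigl([N(i+1,u_i)]\,\big|\,[N(i,u_{i-1})]\bigr)\\
&=\sum_{i=1}^{2j+1}e(u_{i-1}-i+1,\,u_i-i+1)=(2j+1)d+o(1).
\end{align*}
Lemma \ref{arc} with $\beta=\alpha$ and $R^-=R$ shows that $\Ent(Z_\emptyset\mid[R])=d+o(1)$. Since $Z_F$ determines $Z_\emptyset$, we obtain
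\begin{equation}\label{upper}
\Ent(Z_F\mid W)\leq2jd+o(1).
\end{equation}

Next let $\Y\cup\{\lambda\}$ be a system, with $\lambda\notin\Y$, whose rightmost end belongs to $\lambda$. We claim that
\begin{equation}\label{lower}
\Ent(Z_\lambda\mid W,Z_\Y)\geq d-o(1).
\end{equation}
The arcs $\lambda$ and $\alpha_F$ have adjacent ends at $p$, so they are two sides of a triangular region disjoint from $\Y$. Let $\beta$ be the union of its third side with $\tau_1$ and $\tau_2$. This arc lies in a regular neighborhood of $\alpha\cup\lambda$, so $Z_\lambda$ determines $[R^+-\beta]$.

Since $\Y\cup\{\lambda\}$ is a system, $R-(\alpha\cup\Y\cup\beta)$ is connected. It contains $N(2j+2,s)$, and hence a subsurface of genus $s/2-j-1$ with connected boundary. View this subsurface as a disk with bands, and reroute one band along a detour which crosses $\beta$ once and misses $\alpha\cup\Y$. The result is a subsurface $R^-\subset R-(\alpha\cup\Y)$ as in Lemma \ref{arc}. The variable $[R^-]$ determines both $W$ and $Z_\Y$. So the left hand side of (\ref{lower}) is at least $\Ent([R^+-\beta]\mid[R^-])$, and the claim follows.

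Given any system $\Y$, order its loops by their right ends. The chain rule and (\ref{lower}) yield
\[|\Y|d-o(1)\leq\Ent((Z_\lambda)_{\lambda\in\Y}\mid W)\leq\Ent(Z_\Y\mid W).\]

A system $\Y$ which is not full can be enlarged by a loop which has the new rightmost end. Namely, cut $F$ along $\Y$. Each boundary circle of the resulting surface contains a corner at $p$. If there are several circles, join the rightmost corner to a corner on another circle. If there is only one, the genus is positive, and we take a nonseparating loop at the rightmost corner. Completing $\Y$ to a full system in this way and using (\ref{lower}) at each step, we get
\[\Ent(Z_F\mid W)\geq\Ent(Z_\Y\mid W)+(2j-|\Y|)d-o(1).\]
Together with (\ref{upper}) this completes the proof.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition \ref{localprop}]
Fix a loop $\lambda_0$. For $\lambda=f\lambda_0$ with $f\in\Mod(F)$ put $\rho_\lambda(x)=Z_{\lambda_0}(f^{-1}x)$. This is well defined, because the stabilizer of $\lambda_0$ in $\Mod(F)$ is supported in $R^+-(\alpha\cup\lambda_0)$. The variables $\rho_\lambda$ and $Z_\lambda$ determine each other, and $\rho_{f\lambda}(fx)=\rho_\lambda(x)$.

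By Lemma \ref{additive} we have $\Ent(\rho_\lambda\mid W)\leq16\log C$ for large $g$, and the nonnegative numbers
\begin{equation}\label{defects}
\sum_{\lambda\in\Y}\Ent(\rho_\lambda\mid W)-\Ent((\rho_\lambda)_{\lambda\in\Y}\mid W),\qquad
\Ent(Z_\Y\mid W,(\rho_\lambda)_{\lambda\in\Y})
\end{equation}
are $o(1)$. There are only finitely many systems up to $\Mod(F)$. Each of these conditional entropies is an average over the fibres of $W$, and the fibres are $\Mod(F)$-invariant subsets of $\Omega$. By Markov's inequality there is a collection of \emph{good} fibres, of total measure at least $4/5-o(1)$, on which $\rho_\lambda$ has entropy at most $80\log C$ and the quantities (\ref{defects}) are uniformly $o(1)$.

Put $O=N(2j+2,t+1)$. We claim that on each good fibre, all but a proportion $o(1)$ of the points $x$ have the following property.
\begin{itemize}
\item[$(*)$] There is a spin structure $\phi$ on $F$ of order at most $C^{80}$ such that $\Mod(F)[\phi]\,x\subset\Mod(O)\,x$.
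\end{itemize}

It suffices to prove this along a subsequence of an arbitrary sequence of good fibres. On each fibre, label the values of $\rho_{\lambda_0}$ by positive integers in order of decreasing probability. The label $i$ then has probability at most $1/i$, so the expectation of $\log\rho_\lambda$ is at most $80\log C$. Thus the laws are tight, and along a subsequence all finite marginals of $(\rho_\lambda)$ converge in total variation.

The limit is $\Mod(F)$-invariant. By the first quantity in (\ref{defects}) and Pinsker's inequality, the variables of a system are independent in the limit. If $\Ent(A\mid B)\leq\delta$, then $A$ agrees with a function of $B$ with probability at least $1-\delta$. So the second quantity in (\ref{defects}), for two sides of a triangle, shows that in the limit these two sides determine the third. Hence Lemma \ref{group} applies to the limit. It gives a group $Q$ with a central element $z$, and $|Q|\leq C^{80}$ by lower semicontinuity of entropy.

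Fix a full system $\Y$. There are finitely many homomorphisms $\phi:\Pi(F)\to Q$ with $\phi(\zeta)=z$. For each of them fix a finite generating set of $\Mod(F)[\phi]$. With probability $1-o(1)$, the values $\rho_\lambda(x)$, $\lambda\in\Y$, lie in $Q$ and define such a homomorphism $\phi_x$. Again with probability $1-o(1)$, every chosen generator $f$ of $\Mod(F)[\phi_x]$ satisfies
\[\rho_\lambda(fx)=\rho_{f^{-1}\lambda}(x)=\phi_x(f_*^{-1}\hat\lambda)=\rho_\lambda(x)\qquad(\lambda\in\Y).\]
Outside a set of measure $o(1)$, the variable $Z_F$ is a function of $(\rho_\lambda)_{\lambda\in\Y}$. So with probability $1-o(1)$ we have $Z_F(fx)=Z_F(x)$, and hence $fx\in\Mod(O)x$, for all these generators. Since $\Mod(F)$ commutes with $\Mod(O)$, the elements $f\in\Mod(F)$ with $fx\in\Mod(O)x$ form a subgroup. This proves the claim.

The surface $O$ is disjoint from $F$, has connected boundary, and has genus at most $g/4$. So some mapping class which is the identity on $F$ takes $O$ to a disjoint subsurface $O_1$. Property $(*)$ holds for $O_1$ with the same probability as for $O$. Thus it holds for both surfaces with probability at least $3/5-o(1)$.

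For such a point $x$ let $\phi$ be the product of the two spin structures. Its order is at most $C^{160}$. For $f,f_1\in\Mod(F)[\phi]$ we can write $fx=hx$ and $f_1x=h_1x$ with $h\in\Mod(O)$ and $h_1\in\Mod(O_1)$. Then
\[ff_1x=h_1hx=hh_1x=f_1fx.\]
So every commutator in $\Mod(F)[\phi]$ fixes $x$.
\end{proof}

\section{Subgroups of exponential index}\label{global}

Proposition \ref{localprop} only concerns subsurfaces of bounded genus. We use the disk pushing subgroup to pass to the whole surface.

\begin{proposition}\label{contains}
For every $C$ there is some $K_1$ such that for large $g$, every subgroup $\Gamma\subset\Mod(S)$ of index at most $C^{2g}$ contains $D_\phi$ for a spin structure $\phi$ of order at most $K_1$.
\end{proposition}
\begin{proof}
Give $\Omega=\Mod(S)/\Gamma$ the uniform probability measure. Put $K=\lceil C^{160}\rceil$ and $m=m(K)$. Write $S=H_1\bs\cdots\bs H_g$ as a sum of handles with based loops $a_i,b_i$, and put
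\[S_j=H_1\bs\cdots\bs H_j,\qquad V_j=H_2\bs\cdots\bs H_j,\qquad V=V_g,\qquad U=S_5.\]
Let $w$ be the framing of $U$ with the values $(1,0)$ on each handle. Let $P:\Pi(V)\to\Mod(S)$ be the pushing map of $H_1$. For $x\in\Omega$ and $j>m$ let $B_j(x)$ be the orbit of $x$ under $P(\Pi(V_j))$. Let $\Omega_j$ be the set of all $x$ such that
\begin{itemize}
\item $D_U$ fixes $x$,
\item $|B_j(x)|\leq K$, and
\item $P(\ker w|V_5)$ acts trivially on $B_j(x)$.
\end{itemize}
Note that $\Omega_{j+1}\subset\Omega_j$.

\emph{Step 1: There is some $\delta=\delta(K)>0$ such that for every fixed $j>m$ and large $g$, the measure of $\Omega_j$ is at least $\delta$.}

Suppose that $x$ is fixed by $\Mod(S_j)[\psi]'$, where $\psi$ has order at most $K$ and is induced by $w$ on $U$. By Lemmas \ref{transitive} and \ref{kernel}, the groups $D_U$ and $P(\ker\psi|V_j)$ fix $x$. As $\ker\psi|V_j$ is normal in $\Pi(V_j)$, the action on $B_j(x)$ factors through $\psi$. Hence $x\in\Omega_j$.

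By Lemma \ref{exists}, any spin structure of order at most $K$ on $S_j$ can be moved by an element of $\Mod(S_m)$ to one which is induced by $w$ on $U$. This element can be chosen to depend only on the kernel of the restriction to $S_m$. So it can be taken from a finite set $\mathcal F$ which depends only on $K$. By Proposition \ref{localprop}, the sets $h^{-1}\Omega_j$, $h\in\mathcal F$, cover at least half of $\Omega$. Put $\delta=1/(2|\mathcal F|)$.

\emph{Step 2: For some $j$ and some $x\in\Omega_j$, the set $B_j(x)$ is invariant under $P(\Pi(V))$.}

Put $k_j(x)=|B_j(x)|$ for $x\in\Omega_j$, and $k_j(x)=K+1$ otherwise. This is nondecreasing in $j$, so it changes at most $K$ times. Hence there is some $j$ with $m<j\leq m+\lceil5K/\delta\rceil$ such that $k_j\neq k_{j+1}$ on a set of measure at most $\delta/5$. Since $j$ is bounded, Step 1 applies to it for large $g$.

For $x\in\Omega_j$, the stabilizer of the set $B_j(x)$ in $\Pi(V)$ contains $\Pi(V_j)$. In particular it contains $\zeta$, so it is the preimage of a subgroup $\Lambda_x\subset\pi_1(V)$. By the choice of $j$, for $\lambda=a_{j+1}$ we have
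\begin{equation}\label{escape}
\text{the measure of }\{x\in\Omega_j\mid\lambda\notin\Lambda_x\}\text{ is at most }\delta/5.
\end{equation}
Let $Y=H_{j+1}\bs\cdots\bs H_g$. An element $f\in\Mod(Y)$ commutes with $\Mod(S_j)$. So it preserves $\Omega_j$, and by (P1) we have $\Lambda_{fx}=f_*\Lambda_x$. Therefore (\ref{escape}) holds for every nonseparating simple loop $\lambda$ in $Y$. In particular it holds for every product
\[\lambda=a_{j+1}^{\epsilon_{j+1}}\cdots a_g^{\epsilon_g},\qquad\epsilon_i\in\{0,1\},\]
since such a product is either trivial or simple and nonseparating.

Suppose that $a_i\notin\Lambda_x$ for some $i>j$, and take the largest such $i$. Two of these products which differ only in $\epsilon_i$ cannot both lie in $\Lambda_x$. So at least half of the products lie outside $\Lambda_x$. Averaging (\ref{escape}) over the products shows that the set of such $x\in\Omega_j$ has measure at most $2\delta/5$. The same holds for the loops $b_i$. Since $4\delta/5<\delta$, there is some $x\in\Omega_j$ with $\Lambda_x=\pi_1(V)$.

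\emph{Step 3: Construction of $\phi$.}

For this point $x$, the action on $B_j(x)$ defines a spin structure $\phi$ on $V$ of order at most $K_1=K!$, and $P(\ker\phi)$ fixes $x$. On $V_5$ it is induced by $w$. Extend $\phi$ to $S$ by declaring $H_1$ to be standard. Then $(U,w)$ is a standard block. By Proposition \ref{generate}, the group $D_\phi$ fixes $x$ if $g>m(K_1)$. The stabilizer of $x$ is conjugate to $\Gamma$, so a translate of $\phi$ has the required property.
\end{proof}

\begin{lemma}\label{join}
Let $\phi_1,\phi_2$ be spin structures of order at most $K$, and let $g>m(K^2)$. Let $\phi$ be the spin structure with kernel $\ker\phi_1\cdot\ker\phi_2$. Then $D_\phi$ is contained in the group generated by $D_{\phi_1}$ and $D_{\phi_2}$.
\end{lemma}
\begin{proof}
Choose $S=H\bs V$ and a standard block $U$ as in Proposition \ref{generate} for the product $\psi=(\phi_1,\phi_2)$. This is also a standard block for $\phi_1$, $\phi_2$ and $\phi$. Since $\psi(\Pi(V))=\psi(\Pi(S))$, we have
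\[\ker\phi|V=(\ker\phi_1|V)\cdot(\ker\phi_2|V).\]
Now apply Proposition \ref{generate} to each of the three structures.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{twists}]
Assume first that $S$ has boundary. Only the first part of Theorem \ref{main} remains to be shown. Among the spin structures $\phi$ with $D_\phi\subset\Gamma$ choose one of minimal order. By Proposition \ref{contains} this order is at most $K_1$, and we may assume that $K_1\geq C$.

If $\phi_1$ has order at most $K_1$ and $D_{\phi_1}\subset\Gamma$, then Lemma \ref{join} and minimality imply that $\ker\phi_1\subset\ker\phi$. For $f\in\Gamma$ this applies to $\phi_1=\phi\circ f$. So $\Gamma$ preserves $\ker\phi$, and by Proposition \ref{abelian},
\[\Mod(S)[\phi]'=D_\phi\subset\Gamma\subset\Mod(S)\langle\phi\rangle.\]

By the second part of the theorem, applied with $K_1$ in place of $C$, the index of $\Gamma$ equals $|G|^{2g}$ up to a factor which is bounded in terms of $C$. For large $g$ this forces $|G|\leq C$. It also shows that any other structure $\phi_1$ as in the theorem has the same order as $\phi$. As $\ker\phi_1\subset\ker\phi$, the two kernels coincide.

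Now consider the closed surface $\Sigma_g$, and let $S$ be the complement of an open disk in it. The homomorphism $\Mod(S)\to\Mod(\Sigma_g)$ is onto. Its kernel is the disk pushing subgroup, which induces all inner automorphisms of $\Pi(\Sigma_g)$. So for a spin structure $\phi$ on $\Sigma_g$, the group $\Mod(S)[\phi]$ surjects onto $\Mod(\Sigma_g)[\phi]$, and $\Mod(S)\langle\phi\rangle$ is the preimage of $\Mod(\Sigma_g)\langle\phi\rangle$. The admissible curves of $\Sigma_g$ are the images of those of $S$. Thus Theorem \ref{twists}, the second part of Theorem \ref{main} and the uniqueness statement pass from $S$ to $\Sigma_g$.

Given $\Gamma\subset\Mod(\Sigma_g)$, let $\phi$ be the spin structure on $S$ associated with its preimage $\tilde\Gamma$. It remains to show that $\phi$ extends to $\Sigma_g$. Let $c\subset S$ be admissible, and let $c'$ be a band sum of $c$ with $\partial S$. These two nonseparating curves are isotopic in $\Sigma_g$, so an element of the disk pushing subgroup maps $c$ to $c'$. This element lies in $\tilde\Gamma$ and therefore preserves $\ker\phi$. Hence $\phi(c)=\phi(c')=1$, and $\phi$ extends over the disk by Lemma \ref{annulus}.
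\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
Fix a decomposition of the complement of a disk in $\Sigma_g$ into handles. By Lemma \ref{exists}, every orbit of spin structures of order at most $C$ contains one for which the first $g-m$ handles are standard, where $m=m(\lceil C\rceil)$. So the number of orbits of kernels is bounded. By Theorem \ref{main}, for large $g$ each kernel accounts for boundedly many subgroups. Each of the remaining genera contributes a finite number, since mapping class groups are finitely generated.

The second statement follows from the index estimate in Theorem \ref{main}. Every positive integer occurs, as cyclic covers show.
\end{proof}

\begin{proof}[Proof of Corollary \ref{simple}]
Let $Q$ be a simple quotient as in the corollary. It is not abelian, because $\Mod(\Sigma_g)$ is perfect. Let $\Gamma$ be the preimage of a maximal subgroup of $Q$ of index at most $C^{2g}$, and let $\phi$ be its $G$-spin structure. Perfectness also shows that $G$ is not trivial.

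Choose a simple quotient $G_0$ of $G$, and let $N$ be the intersection of the kernels of all epimorphisms $G\to G_0$. The stabilizer of $\phi^{-1}(N)$ contains $\Gamma$, and by Theorem \ref{main} it is a proper subgroup. So it equals $\Gamma$. Since $\phi^{-1}(N)$ is an intersection of kernels of $G_0$-spin structures, $Q$ is a quotient of the permutation group which $\Mod(\Sigma_g)$ induces on the set of all such kernels.

If $G_0=\Z/p\Z$, this action factors through the action on $H^1(UT\Sigma_g,\Z/p\Z)$. The image of the latter is an extension of $\mathrm{Sp}(2g,\Z/p\Z)$ with abelian kernel. Hence $Q=\mathrm{PSp}(2g,\Z/p\Z)$.

If $G_0$ is not abelian, then its center is trivial, and the $G_0$-spin structures are the epimorphisms $\pi_1(\Sigma_g)\to G_0$. By Theorem 7.4 of \cite{DT06}, for large $g$ the orbits of their kernels correspond to the elements of $H_2(G_0,\Z)/\mathrm{Out}(G_0)$, and $\Mod(\Sigma_g)$ acts on each orbit as the full alternating group. So $Q$ is a simple quotient of a subdirect product of these alternating groups, and hence is one of them.

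For $G_0=A_5$ this gives alternating quotients of degree less than $60^{2g}$. Taking $C=60$ above, we see that the smallest degree is the size of one of the two orbits for $A_5$. These orbits are distinguished by whether an epimorphism lifts to $\mathrm{SL}(2,\Z/5\Z)$. By the Frobenius formula, for a fixed perfect group $G$ there are $(1+o(1))|G|^{2g-1}$ homomorphisms $\pi_1(\Sigma_g)\to G$, and almost all of them are onto. So $(1+o(1))\,120^{2g-1}/2^{2g}$ of the epimorphisms onto $A_5$ lift, which is asymptotically half of them. Since $|\mathrm{Aut}(A_5)|=120$, each of the two orbits has $(1+o(1))\,60^{2g-1}/240$ elements.
\end{proof}

\end{document}
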